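\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathfrak n}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Sharp convergence rate of the systematic scan Gibbs sampler\\ for log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gibbs sampler that visits $k$ blocks of coordinates in a fixed order, for an arbitrary log-concave measure on $\R^N$. No smoothness or weak dependence is assumed. Up to logarithmic factors, $N\kappa$ sweeps suffice from a warm start, where $\kappa$ depends only on the covariance matrix. For isotropic measures this is $Nk$ sweeps, and we show that this order is sharp. In particular the worst case is $N^2$ sweeps for the coordinatewise sampler, where earlier results give $N^4$ on convex bodies, and $N$ sweeps for the two-block sampler. We also obtain a concentration inequality for empirical means. The main tool is a trace inequality for vector fields.
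\end{abstract}

\section{Introduction}

Consider a probability measure
\[
\mu(dx)=e^{-V(x)}dx \quad\text{on }\R^N,\qquad V:\R^N\to\R\cup\{+\infty\}\ \text{convex},
\]
with $N$ large. The uniform law on a convex body is an example. Split the coordinates into $k\ge2$ blocks, $x=(x^1,\dots,x^k)$. Let $P_j$ be the Markov kernel that redraws $x^j$ from its conditional law given the other blocks. The \emph{systematic scan Gibbs sampler} is the Markov chain $(Z_n)_{n\ge0}$ with kernel
\[
P=P_1P_2\cdots P_k .
\]
One step of this chain is a \emph{sweep}. The case $k=N$ is the usual coordinatewise sampler, and $k=2$ is the data augmentation algorithm.

Wang and Wu \cite{WW} considered two questions about this chain in high dimension:
\begin{itemize}
\item[(1)] how many sweeps bring the law of $Z_n$ close to $\mu$;
\item[(2)] how many sweeps make $\frac1n\sum_{i=1}^nf(Z_i)$ a reliable estimate of $\mu(f)$.
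\end{itemize}
They answered both under Dobrushin's uniqueness condition, which requires the coordinates to be weakly dependent. We treat both for all log-concave measures.

For Gaussian measures, question (1) reduces to linear algebra \cite{RS}. For discrete systems with interactions of bounded degree, Blanca and Rafid \cite{BR} recently replaced Dobrushin's condition by approximate tensorization of entropy. For continuous targets, Ascolani, Lavenant and Zanella \cite{ALZ} found the sharp rate of the \emph{random} scan when $V$ is smooth and strongly convex. Goyal, Deligiannidis and Kantas \cite{GDK} treated both scans under isoperimetry and regularity assumptions.

These results do not cover convex bodies. There, polynomial bounds for the random scan were proved in \cite{LV,NS} and improved in \cite{Fer}. The best one we know is due to Kook and Vempala \cite{KV}. On an isotropic body it gives a spectral gap of order at least $N^{-3}$ per update. Combined with the comparison theorem of Gaitonde and Mossel \cite{GM}, it bounds the mixing time of the systematic scan from a warm start by $N^4$ sweeps, up to logarithms. We show that the correct exponent is $2$, and we find the correct order for block samplers as well.

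As in \cite{KV}, we write a function as the divergence of a vector field and split the field along the coordinates. The pieces are not tangent to the boundary of the body, and their normal components have to be controlled. The new ingredient is Proposition \ref{prop:trace}, a smoothed version of the inequality
\[
\int_{\partial K}\frac{(w\cdot \mathbf n)^2}{x\cdot \mathbf n}\ \lesssim\ \int_K |w|^2+|\nabla w|^2
\]
for vector fields $w$ on an isotropic body $K$ with unit normal $\mathbf n$. Only logarithms are lost, whereas the usual trace inequality loses a factor $N$. Boundary inequalities of this type were studied by Kolesnikov and Milman \cite{KM}. Our proof uses the estimate behind the recent solution of the logarithmic Brunn--Minkowski conjecture \cite{OAI,LSX}, mass transport, and a chaining argument. Question (2) is then handled by the method of moments.

Section \ref{sec:main} states the results, and Section \ref{sec:proofs} contains the proofs.

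\section{Main results}\label{sec:main}

The letters $C,c$ denote positive absolute constants that may change from line to line. A measure is \emph{isotropic} if it has mean zero and identity covariance. An initial law $\nu$ is \emph{$M$-warm} if $\nu\le M\mu$. We write $\|\nu-\mu\|_{\rm TV}$ for the $L^1$ distance between the densities.

\subsection{The linear interdependence coefficient}

Let $X\sim\mu$. For $1\le j\le k-1$, let $\rho_j$ be the largest correlation between a \emph{linear} function of $(X^1,\dots,X^j)$ and a \emph{linear} function of $(X^{j+1},\dots,X^k)$. Put
\begin{equation}\label{eq:kappa}
\kappa=\sum_{j=1}^{k-1}\frac1{1-\rho_j^2}.
\end{equation}
This number is finite and depends only on the covariance matrix. It equals $k-1$ when the blocks are uncorrelated, and it is unchanged when their order is reversed.

\subsection{Facts about log-concave measures}

Besides Pr\'ekopa's theorem on marginals, we use the following facts about a log-concave probability measure $\pi$ on $\R^d$.
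\begin{itemize}
\item[(F1)] $\Var_\pi f\le C\|\Cov\pi\|\int|\nabla f|^2d\pi$. This is the Kannan--Lov\'asz--Simonovits conjecture, now proved; see \cite{BKL,BaKa}. Klartag's earlier bound \cite{Kl23} would serve, at the price of more logarithms.
\item[(F2)] If $\pi$ is centered, its density is at most $e^d$ times its value at $0$ \cite{Fra}.
\item[(F3)] Affine functions satisfy $\|\ell\|_{L^2(\pi)}\le C\|\ell\|_{L^1(\pi)}$ (Borell's lemma).
\item[(F4)] Let $\pi=e^{-U}dx$ with $U-\alpha|x|^2/2$ convex. Then $\Var_\pi f\le\alpha^{-1}\int|\nabla f|^2d\pi$, and $\pi(f>\pi f+s)\le e^{-\alpha s^2/2}$ for $1$-Lipschitz $f$. If $U$ is smooth, put $\partial_i^*=\partial_iU-\partial_i$, $\partial^*w=\sum_i\partial_i^*w_i$ and $\cL=\partial^*\nabla$. For smooth compactly supported vector fields,
\begin{equation}\label{eq:bochner}
\int(\partial^*w)^2d\pi=\int\Big(w\cdot\nabla^2U\,w+\sum_{i,j}\partial_iw_j\,\partial_jw_i\Big)d\pi .
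\end{equation}
Moreover $\|\nabla^2u\|_2\le\|\cL u\|_2$ on the domain of $\cL$, and $\|\nabla e^{-s\cL}f\|_\infty\le(2s)^{-1/2}\|f\|_\infty$. See \cite{BGL}.
\end{itemize}
Derivatives of vector fields are always measured in the Hilbert--Schmidt norm.

\subsection{Main results}

\begin{theorem}[One sweep]\label{thm:sweep}
Let $\mu$ be log-concave on $\R^N$. For every measurable $f$ with $|f|\le1$ and every $\delta\in(0,\frac12]$,
\begin{equation}\label{eq:sweep}
\Var_\mu f\le CN\kappa\log^6\Big(\frac{N\kappa}\delta\Big)\Big(\|f\|_{L^2(\mu)}^2-\|Pf\|_{L^2(\mu)}^2\Big)+\delta .
\end{equation}
The same holds for the adjoint $P^*=P_k\cdots P_1$.
\end{theorem}

\begin{theorem}[Convergence rate]\label{thm:rate}
\leavevmode
\begin{itemize}
\item[(a)] Let $\mu$ be log-concave on $\R^N$, let $\nu$ be $M$-warm and let $\eps\in(0,\frac12]$. Then
\[
\|\nu P^n-\mu\|_{\rm TV}\le\Big\|\frac{d(\nu P^n)}{d\mu}-1\Big\|_{L^2(\mu)}\le\eps
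\qquad\text{for }\ n\ge CN\kappa\log^7\Big(\frac{N\kappa M}{\eps}\Big).
\]
\item[(b)] Let $k$ divide $N$, take blocks of equal size, and let $\mu$ be uniform on the cross-polytope $\{\|x\|_1\le1\}$. This measure is isotropic up to a dilation, so $\kappa=k-1$. There is a $2$-warm $\nu$ such that
\[
\|\nu P^n-\mu\|_{\rm TV}\ge c\exp\Big(-\frac{Cn}{Nk}\Big)\qquad\text{for all }n\ge0 .
\]
\end{itemize}
\end{theorem}

Thus the worst mixing time from a warm start, over isotropic log-concave measures, is $Nk$ sweeps up to logarithmic factors. We have not tried to optimize the powers of the logarithm.

\begin{remark}
Under Dobrushin's condition, \cite{WW} gives convergence in $O(\log N)$ sweeps in a Wasserstein metric, with no convexity and no warm start. That condition fails on simple convex bodies. For the cross-polytope with $k=N$, every off-diagonal Dobrushin coefficient equals $1/2$, so the row sums are $(N-1)/2$. Theorem \ref{thm:rate} has no smallness condition.
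\end{remark}

\begin{remark}
For $k=2$ the rate of the sampler is governed by the maximal correlation of the two blocks over \emph{all} functions \cite{LWK}. For a Gaussian measure it equals the linear correlation $\rho=\rho_1$, and the relaxation time is $1/(1-\rho^2)$. Inequality \eqref{eq:chain} below gives, for every log-concave pair and all $|f|,|g|\le1$,
\[
\Var f(X^2)\le\frac{CN}{1-\rho^2}\log^6\Big(\frac{N}{(1-\rho^2)\delta}\Big)\,\E\big(f(X^2)-g(X^1)\big)^2+\delta .
\]
So, from a warm start, data augmentation loses at most a factor of about $N$ against the Gaussian with the same covariance.

This is sharp for every $\rho$. Let $\xi$ be uniform on $[-\sqrt3,\sqrt3]^{N-1}$, with components $\xi^\parallel$ along the main diagonal and $\xi^\perp$ orthogonal to it. Let $G$ be an independent standard normal variable. Put $X^1=\sqrt{1-\rho^2}\,\xi^\parallel+\rho G$ and $X^2=(\xi^\perp,G)$. The chord through $\xi$ parallel to the diagonal has length $\sqrt{N-1}\,(2\sqrt3-\max_i\xi_i+\min_i\xi_i)$, whose mean square is at most $C/N$. Hence $\E\Var(X^1|X^2)\le C(1-\rho^2)/N$, while $\Var X^1=1$.
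\end{remark}

\begin{remark}
The estimate of \cite{KV} is a true spectral gap, so it depends better than ours on $M$ and is preferable for a cold start. For general log-concave measures, however, $N$ and $\kappa$ do not control the gap, and the term $\delta$ in \eqref{eq:sweep} is needed. On $\R^2$, put $s=x_1+x_2$ and take a density proportional to $e^{-s}$ on $\{s\ge0,\ |x_1-x_2|\le1-s/R\}$. Then $\kappa$ stays bounded as $R\to\infty$. Within bounded distance of the apex, a sweep changes $s$ by $O(1/R)$. So $f=(s-R+1)_+$ satisfies
\[
\|f\|_2^2-\|Pf\|_2^2\le\E_\mu\big(f(Z_1)-f(Z_0)\big)^2\le CR^{-2}\Var_\mu f .
\]
\end{remark}

We turn to the computation of $\mu(f)$.

\begin{theorem}[Concentration]\label{thm:conc}
Let $\mu$ be log-concave on $\R^N$, let $\nu$ be $M$-warm, let $|f|\le1$ and let $t,\eta\in(0,\frac12]$. Then
\[
\PP_\nu\Big(\Big|\frac1n\sum_{i=1}^nf(Z_i)-\mu(f)\Big|\ge t\Big)\le\eta
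\qquad\text{for }\ n\ge\frac{CN\kappa}{t^2}\log^7\Big(\frac{N\kappa}t\Big)\log^8\Big(\frac M\eta\Big).
\]
\end{theorem}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Two tools from convex geometry}

The two lemmas of this subsection are essentially known. We prove them in the form we need. The first comes from Eldan's stochastic localization \cite{El}. It follows Eldan and Lehec \cite{EL} and Bizeul and Klartag \cite{BK}.

\begin{lemma}\label{lem:loc}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $d\ge2$, $L\ge\log(2d)$ and $\alpha=c_0/L$. Let $X$ be a centered log-concave vector in $\R^d$ with $\frac12I\le\Cov X\le2I$.
\begin{itemize}
\item[(a)] If $G$ is a standard Gaussian vector independent of $X$, then
$\|\Cov(X\,|\,X+\alpha^{-1/2}G)-\Cov X\|\le\frac14$ with probability at least $1-e^{-L}$.
\item[(b)] $X$ can be coupled with a standard Gaussian vector $\Gamma$ so that
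$\E\big|\E[X|\Gamma]-\frac{\sqrt\alpha}4\Gamma\big|^2\le8de^{-L}$.
\end{itemize}
\end{lemma}

\begin{proof}
Observe $tX+B'_t$, where $B'$ is an independent Brownian motion. Let $m_t$ and $A_t$ be the conditional mean and covariance of $X$. There is a Brownian motion $B$ in the observation filtration such that (see \cite{KL})
\[
dm_t=A_t\,dB_t,\qquad dA_t=\sum_iH_{e_i}dB_t^i-A_t^2dt,\qquad H_\theta=\E_t[(\theta\cdot\bar X)\,\bar X\otimes\bar X],
\]
where $\bar X=X-m_t$. For a unit vector $\theta$ we have $\sum_i|H_{e_i}\theta|^2=\|H_\theta\|_{\rm HS}^2=\Cov_t(\theta\cdot\bar X,\bar X\cdot H_\theta\bar X)$. Cauchy--Schwarz and (F1) therefore give $\sum_iH_{e_i}^2\le C\|A_t\|^3I$.

Let $T$ be the first time at which $\|A_t-A_0\|=\frac14$, and let $Q_t$ be the martingale part of $A_t-A_0$. The second derivative of $\tr e^Q$ in a direction $H$ is at most $\tr(e^QH^2)$. So It\^o's formula gives $\E\tr e^{\lambda Q_{\alpha\wedge T}}\le de^{C\lambda^2\alpha}$ for real $\lambda$. The drift up to time $\alpha\wedge T$ has norm at most $9\alpha$. For small $c_0$ it follows that $\PP(T\le\alpha)\le2de^{-c/\alpha}\le e^{-L}$. This proves (a).

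For (b), put $\tilde A_t=A_t$ for $t<T$ and $\tilde A_t=I$ afterwards, so that $\tilde A_t\ge\frac14I$. With another independent Brownian motion $B''$, define
\[
\tilde m_t=\int_0^t\tilde A\,dB,\qquad \tilde B_t=\int_0^t(4\tilde A)^{-1}dB+\int_0^t\big(I-(4\tilde A)^{-2}\big)^{1/2}dB''.
\]
Then $\tilde B$ is a Brownian motion, and $\tilde m-\tilde B/4$ has zero covariation with it. By martingale representation for $\tilde B$, we get $\E[\tilde m_\alpha|\tilde B_\alpha]=\tilde B_\alpha/4$. Also $\E[X|\tilde B_\alpha]=\E[m_\alpha|\tilde B_\alpha]$ and
\[
\E|m_\alpha-\tilde m_\alpha|^2\le2\E[\tr A_T+\alpha d\,;\,T<\alpha]\le8de^{-L}.
\]
Take $\Gamma=\tilde B_\alpha/\sqrt\alpha$.
\end{proof}

The second lemma is the moment-coordinate estimate behind the logarithmic Brunn--Minkowski inequality. We credit it to \cite{OAI}, and its use without symmetry to Liu, Sun and Xiong \cite{LSX}. It rests on the moment measures of \cite{CK,Kl14}.

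\begin{lemma}\label{lem:moment}
Let $e^{-U}dx$ be a centered probability measure on $\R^d$, with expectation $\E$. Assume that $U$ is smooth and $\alpha I\le\nabla^2U\le\beta I$, where $0<\alpha\le\beta<\infty$. There are a smooth bounded field $\tau$ of positive definite matrices and a space $\mathcal T$ of smooth compactly supported fields of symmetric matrices with the following properties. For $A\in\mathcal T$ write $b_i=\sum_j\partial_j^*A_{ij}$ and $g=\partial^*b$.
\begin{itemize}
\item[(a)] $\E[\tau\nabla h]=\E[xh]$ for smooth bounded $h$ with bounded gradient.
\item[(b)] Every function in $L^2$ orthogonal to the affine functions is an $L^2$ limit of such functions $g$.
\item[(c)] $\E g^2\ge\E\,b\cdot\nabla^2U\,b+\E\tr(A\tau^{-1}A\nabla^2U)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The coordinates.} Consider the functions $\Psi$ with $\Psi(0)=0$, $\nabla\Psi(0)=0$ and $\beta^{-1}I\le\nabla^2\Psi\le\alpha^{-1}I$. They form a convex compact subset of $C^1_{\rm loc}$. Send $\Psi$ to the Brenier potential from the normalized measure $e^{-\Psi}$ to $e^{-U}$, translated so that its minimum is $0$ and is attained at $0$. This map preserves the set, by Caffarelli's contraction theorem \cite{Caf} applied in both directions. It is continuous by uniqueness of the Brenier map. So it has a fixed point $\Psi$.

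After adding a constant to $\Psi$, some translate $\nabla\Psi(\cdot-y_0)$ pushes the probability measure $e^{-\Psi}dy$ to $e^{-U}dx$. Both $\nabla\Psi(\cdot-y_0)$ and $\nabla\Psi$ have mean zero under $e^{-\Psi}$, so strong convexity forces $y_0=0$. Thus
\begin{equation}\label{eq:MA}
\log\det\nabla^2\Psi=U(\nabla\Psi)-\Psi ,
\end{equation}
and $\Psi$ is smooth by Caffarelli's regularity theory. Put $x=\nabla\Psi(y)$ and $\tau(x)=\nabla^2\Psi(y)$.

We sum over repeated indices. The derivatives $D_i=\partial/\partial y_i=\tau_{ij}\partial_j$ commute. Their adjoints are $D_i^*=x_i-D_i$, which gives (a), and $D_iD_j^*=D_j^*D_i+\tau_{ij}$. Let $\cA=\partial_i^*D_i=D_i^*\partial_i$. Let $\mathcal T$ consist of the fields $A=\tau H\tau$ with $H=\nabla_x^2f$ and $f\in C_c^\infty$. Then
\[
b_i=D_l^*D_i\partial_lf=D_i(\cA-1)f,\qquad g=\cA(\cA-1)f,\qquad \E fg=\E\tr(HA).
\]

\emph{Proof of (b).} The operator $\cA$ is a weighted Laplacian for the complete metric $\tau^{-1}$. By Chernoff's theorem \cite{Ch}, $C_c^\infty$ is a core for $\cA^2$. So the functions $g$ are dense in the orthogonal complement of $\ker\cA(\cA-1)$. The inequality $\E f\cA(\cA-1)f\ge\beta^{-2}\E|\nabla^2f|^2$ extends from the core. It shows that this kernel consists of affine functions.

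\emph{Proof of (c).} The matrix $J=(D_jb_i)$ is symmetric, and $\partial_jb_i=(J\tau^{-1})_{ij}$. Use \eqref{eq:bochner} and expand $\|\tau^{-1/2}J\tau^{-1/2}-\tau^{1/2}H\tau^{1/2}\|_{\rm HS}^2\ge0$. This gives
\begin{equation}\label{eq:m1}
\E g^2-\E\,b\cdot\nabla^2U\,b=\E\tr(J\tau^{-1}J\tau^{-1})\ge2\E\tr(HJ)-\E\tr(HA).
\end{equation}
By the commutation rule,
\begin{equation}\label{eq:m2}
\E\tr(HJ)=\E R_1+\E\tr(HA),\qquad R_1=D_lH_{ij}\,D_j(\tau H)_{il}.
\end{equation}
Differentiating \eqref{eq:MA} twice gives (see \cite{Kl14} or \cite[Lemma 2.4]{Let})
\[
\tau_{ij}=\cA\tau_{ij}+S_{ij}+(\tau\nabla^2U\tau)_{ij},\qquad S_{ij}=\tr\big(\tau^{-1}(D_i\tau)\tau^{-1}(D_j\tau)\big).
\]
Multiply by $(H\tau H)_{ij}$ and integrate by parts:
\begin{equation}\label{eq:m3}
\E\tr(HA)=\E R_2+\E\tr(A\tau^{-1}A\nabla^2U),\qquad R_2=\partial_l(H\tau H)_{ij}D_l\tau_{ij}+\tr(H\tau HS).
\end{equation}
By \eqref{eq:m1}--\eqref{eq:m3}, it suffices to show that $2R_1+R_2\ge0$ pointwise.

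Both $R_1$ and $R_2$ are invariant under a linear change of $x$ together with the dual change of $y$. So at a given point we may assume $\tau=I$ and $H=\operatorname{diag}(t_i)$. Write $f_{ijl}=\partial_i\partial_j\partial_lf$, $\Psi_{ijl}=D_iD_jD_l\Psi$ and $\bar t=(t_i+t_j+t_l)/3$. Both tensors are symmetric. Summing over $i,j,l$, we find
\[
R_1=\sum\big(f_{ijl}^2+\bar t f_{ijl}\Psi_{ijl}\big),\qquad
R_2=\sum\Big(2\bar tf_{ijl}\Psi_{ijl}+\frac{(t_i+t_j)^2+(t_j+t_l)^2+(t_l+t_i)^2}6\,\Psi_{ijl}^2\Big).
\]
The fraction is at least $2\bar t^2$. Hence $2R_1+R_2\ge2\sum(f_{ijl}+\bar t\,\Psi_{ijl})^2\ge0$.
\end{proof}

\subsection{The construction of the smoothed measures}\label{sec:model}

Fix $d\ge2$, $L\ge\log(2d)$ and $\alpha=c_0/L$. The symbol $\negl$ denotes any quantity bounded by $C(d\kappa L)^Ce^{-cL}$. We will reduce Theorem \ref{thm:sweep} to measures $\pi$ of the following kind.
\begin{itemize}
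\item[(H)] $\pi=Z^{-1}e^{-W}\mathbf 1_K\,dx$ is a centered probability measure on $\R^d$ with $\frac12I\le\Cov\pi\le2I$. Here $W(x)=\frac\alpha2|x|^2-\xi_0\cdot x$, and $K=\{x:\max_ja_j\cdot x\le1\}$ is a bounded polytope.
\end{itemize}
The function $a_j\cdot x$ has mean zero and is at most $1$. So (F3) gives $|a_j|\le C$. By convexity and (F2), $W(rx)\le W(x)+(1-r)d$ for $x\in K$ and $0\le r\le1$. A change of variables yields
\begin{equation}\label{eq:dil}
\big(1-2d(1-r)\big)\int h(rx)\,d\pi(x)\le\int_{rK}h\,d\pi\qquad\text{for }h\ge0,\quad 1-\tfrac1{4d}\le r\le1 .
\end{equation}
The function $r\mapsto\int_{rK}e^{-W}$ is log-concave. So \eqref{eq:dil} also gives $\int_{(1+r)K}e^{-W}\le e^{2dr}Z$ for $r\ge0$.

For $0<\eps\le\frac1{4d}$ put
\[
q=L/\eps,\qquad \varphi_0(x)=q\big(\max_ja_j\cdot x-1+\eps\big)_+ .
\]
Let $\varphi$ be the convolution of $\varphi_0$ with a smooth even probability density supported in the ball of radius $1/(q\max_j|a_j|)$. Then $\varphi$ is smooth and convex, and $\varphi_0\le\varphi\le\varphi_0+1$. Define a probability measure and a vector field on $\R^d$ by
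\[
\pi_\eps=Z_\eps^{-1}e^{-W-\varphi}dx,\qquad p=\nabla\varphi,\qquad\text{so that } |p|\le Cq .
\]
By \eqref{eq:dil}, $Z_\eps\ge Z/(2e)$. Since $q\ge4d$,
\[
\int_{K^c}e^{-W-\varphi}\le e^{-L}\int_0^\infty qe^{-qr}e^{2dr}Z\,dr\le2e^{-L}Z .
\]
Hence $Z_\eps\le3Z$, and
\begin{equation}\label{eq:comp}
\pi\le C\pi_\eps\ \text{ on }(1-\eps)K,\qquad \pi_\eps\le C\pi\ \text{ on }K,\qquad \pi_\eps(K^c)\le Ce^{-L}.
\end{equation}

Let $\Lambda^*(z)=\sup_\xi\{\xi\cdot z-\log\int e^{\xi\cdot x}d\pi\}$ be the Cram\'er transform of $\pi$. It is convex and nonnegative. Its value at the mean of a probability measure is at most the entropy of that measure relative to $\pi$. By (F3) and $e^s\ge1+s+s_+^2/2$, we have $\log\int e^{\xi\cdot x}d\pi\ge c|\xi|^2$ for $|\xi|\le1$. By convexity this implies
\begin{equation}\label{eq:small}
\Lambda^*(z)\le C|z|^2\qquad\text{for }|z|\le c_1 ,
\end{equation}
with $c_1>0$ absolute. Put $\Phi(z)=\Lambda^*(z)+\Lambda^*(-z)$.

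The next lemma says that $\Phi(z)$ bounds the cost of moving every facet inwards by a multiple of $(a_j\cdot z)^2$. It is an inequality of logarithmic Brunn--Minkowski type for $K+z$ and $K-z$. The use of the minimizing exponential tilt comes from \cite{LSX}.

\begin{lemma}\label{lem:push}
There is an absolute constant $c_2>0$ such that, under {\rm(H)}, for every $z\in\R^d$ the set
\[
K_z=\{x:\ a_j\cdot x+c_2(a_j\cdot z)^2\le1\text{ for all }j\}
\]
satisfies $\pi(K_z)\ge e^{-\Phi(z)/2}$.
\end{lemma}

\begin{proof}
We may assume $\Phi(z)<\infty$. Then $\pm z$ are interior points of $K$, so $\beta_j=a_j\cdot z$ satisfies $|\beta_j|<1$. Take $c_2\le\frac14$, and for $|t|\le1$ put
\[
h_j(t)=1+t\beta_j-c_2(1-t^2)\beta_j^2 .
\]
Then $h_*\le h_j\le2$ for some $h_*>0$. Also $|h_j'|\ge|\beta_j|/2$ and $h_j''=2c_2\beta_j^2$. The polytope $\{a_j\cdot x\le h_j(t)\ \forall j\}$ equals $K\pm z$ at $t=\pm1$ and $K_z$ at $t=0$.

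Fix $\omega\ge8/h_*$ and put $s_j=a_j\cdot x$. Define
\[
U_t(x)=\frac\alpha2|x|^2+\sum_j\log\big(1+e^{\omega(s_j-h_j(t))}\big),\qquad F(t)=\min_\xi\log\int e^{\xi\cdot x-U_t(x)}dx .
\]
We claim that $F$ is concave. At the minimizing $\xi$, the probability measure proportional to $e^{\xi\cdot x-U_t}$ is centered, so Lemma \ref{lem:moment} applies to it. Let $\E$ be its expectation. Let $\chi(r)=e^r/(1+e^r)$, and write $\chi_j,\chi_j',\chi_j''$ for the values of $\chi,\chi',\chi''$ at $\omega(s_j-h_j)$. Differentiating the minimum gives
\begin{equation}\label{eq:F2}
F''=\Delta^2-\sum_j\big(\omega^2h_j'^2\,\E\chi_j'-\omega h_j''\,\E\chi_j\big),
\end{equation}
where $\Delta$ is the $L^2$ distance from $\sum_j\omega h_j'\chi_j$ to the affine functions.

Take $A,b,g$ as in Lemma \ref{lem:moment}. Integration by parts gives
\[
\E g\chi_j=\omega\,\E[\chi_j'\,a_j\cdot b]=\omega^2\,\E[\chi_j''\,a_j\cdot Aa_j].
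\]
We have $\nabla^2U_t\ge\omega^2\sum_j\chi_j'\,a_j\otimes a_j$ and $|\chi''|\le\chi'$. Moreover $\omega\E[\chi_j'\,a_j\cdot\tau a_j]=\E s_j\chi_j$ by part (a). Part (c) and Cauchy--Schwarz now give
\[
\E g^2\ge\sum_j\omega^2\,\E\Big[\chi_j'(a_j\cdot b)^2+\chi_j'\frac{(a_j\cdot Aa_j)^2}{a_j\cdot\tau a_j}\Big]
\ge\sum_j(\E g\chi_j)^2\Big(\frac1{\E\chi_j'}+\frac1{\omega\E s_j\chi_j}\Big).
\]
By part (b), $\Delta^2\le\sup_g\{2\sum_j\omega h_j'\E g\chi_j-\E g^2\}$. Maximize each term separately and insert the result in \eqref{eq:F2}:
\begin{equation}\label{eq:F3}
F''\le\sum_j\Big(\omega h_j''\,\E\chi_j-\frac{\omega^2h_j'^2(\E\chi_j')^2}{\E\chi_j'+\omega\E s_j\chi_j}\Big).
\end{equation}

We next check that
\begin{equation}\label{eq:wall}
\E\big[(1+(s_j)_+)\chi_j\big]\le C\,\E\chi_j' .
\end{equation}
Drop the index $j$. The variable $s$ is centered, and its density is $m(s)/(1+e^{\omega(s-h)})$ with $m$ log-concave. By (F2), the logarithmic derivative of this density at $h/2$ is at most $2/h$. Hence $(\log m)'\le2/h+\omega e^{-\omega h/2}\le\omega/2$ on $[h/2,\infty)$. It follows that $\E[(1+s)\chi\,;\,s>h]\le Cm(h)/\omega$. Integration over $[h-1/\omega,h]$ shows that $\E\chi'\ge c\,m(h)/\omega$. Finally $(1+s_+)\chi\le6\chi'$ on $\{s\le h\}$. This proves \eqref{eq:wall}.

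By \eqref{eq:F3} and \eqref{eq:wall}, $F''\le\sum_j\omega\beta_j^2(Cc_2-c)\E\chi_j'\le0$ if $c_2$ is small. So $2F(0)\ge F(1)+F(-1)$.

Let $\omega\to\infty$. The choice $\xi=\xi_0$ gives $\limsup F(0)\le\log(Z\pi(K_z))$. At $t=\pm1$, the convex functions of $\xi$ under the minimum converge pointwise to a coercive limit, so their minima converge. Therefore
\[
F(\pm1)\to\min_\xi\log\int_{K\pm z}e^{\xi\cdot x-\alpha|x|^2/2}dx=\log Z+\frac\alpha2|z|^2\pm\xi_0\cdot z-\Lambda^*(\mp z).
\]
Adding the two limits proves the lemma.
\end{proof}

\subsection{The trace inequality}

In this subsection we assume (H) and take $\eps=\frac1{4d}$, so that $q=4dL$. Norms without a subscript are those of $L^2(\pi_\eps)$. We begin with vector fields of constant direction.

\begin{lemma}\label{lem:scalar}
For $z\in\R^d$ and a real function $u\in H^1(\pi_\eps)$,
\[
\|u\,(z\cdot p)\|^2\le Cq\Big[\big(|z|^2+\Phi(z)\big)\|u\|^2+L\|\nabla u\|^2\Big].
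\]
\end{lemma}

\begin{proof}
We adapt Cordero-Erausquin's transport proof of the logarithmic Sobolev inequality \cite{CE}. We may assume that $\Phi(z)<\infty$, $u\in C_c^\infty$ and $\|u\|=1$. Put $K'=(1-\eps)K_z$. By \eqref{eq:dil} and Lemma \ref{lem:push}, $\pi(K')\ge\frac12e^{-\Phi(z)/2}$.

For $x\in\R^d$ and $y\in K'$ we have
\begin{equation}\label{eq:tangent}
\varphi(x)+p(x)\cdot(y-x)+\frac{c_2}{2q}(z\cdot p(x))^2\le1 .
\end{equation}
Indeed, consider the same expression for $\varphi_0$ at a point $x'$ of differentiability. It equals either $0$ or $q(a_j\cdot y+\frac{c_2}2(a_j\cdot z)^2-1+\eps)$ for some $j$, so it is nonpositive. If $x-x'$ lies in the support of the mollifier, replacing $y-x'$ by $y-x$ adds at most $1$. Averaging over $x'$ and using Jensen's inequality gives \eqref{eq:tangent}.

Let $T(x)=x+\theta(x)$ be the Brenier map from $u^2\pi_\eps$ to $\pi(\cdot\,|K')$, and put $U=W+\varphi$. Use the Monge--Amp\`ere equation and $\log\det\nabla T\le\tr\nabla\theta$, with derivatives in the sense of Alexandrov. Almost everywhere for $u^2\pi_\eps$ we get
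\[
\log u^2-U-\log Z_\eps\le-W(T)-\log(Z\pi(K'))+\tr\nabla\theta .
\]
By \eqref{eq:tangent},
\[
W(T)\ge U+\nabla U\cdot\theta+\frac\alpha2|\theta|^2+\frac{c_2}{2q}(z\cdot p)^2-1 .
\]
Integrate against $u^2\pi_\eps$. The distributional divergence of $\theta$ dominates $\tr\nabla\theta$, and $\int u^2\log u^2d\pi_\eps\ge0$. Hence
\[
\frac{c_2}{2q}\|u\,(z\cdot p)\|^2\le C+\frac{\Phi(z)}2-\int\Big(2u\nabla u\cdot\theta+\frac\alpha2u^2|\theta|^2\Big)d\pi_\eps
\le C+\frac{\Phi(z)}2+\frac2\alpha\|\nabla u\|^2 .
\]
This proves the lemma for $|z|\ge c_1$. For smaller $z\ne0$, apply it to $c_1z/|z|$ and use \eqref{eq:small}.
\end{proof}

We now let the direction depend on the point. The trivial bound is $\|w\cdot p\|^2\le Cq^2\|w\|^2$. The next result saves a factor of order $d$, up to logarithms.

\begin{proposition}[Trace inequality]\label{prop:trace}
For every bounded vector field $w\in H^1(\pi_\eps;\R^d)$,
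\[
\|w\cdot p\|^2\le CqL^3\big(\|w\|^2+L\|\nabla w\|^2\big)+\negl\,\|w\|_\infty^2 .
\]
\end{proposition}

We reveal the value of $w$ through Gaussian observations of increasing precision. At noise level $\eta$, the information revealed is of order $\eta^{-2}$. On the other hand the increment of our estimate of $w$ can be magnified by about $\eta^{-1}$ before Lemma \ref{lem:scalar} is applied, and the two effects cancel. A similar balance drives the chaining argument of Rudelson and Vershynin \cite{RV}. For mutual information in place of covering numbers, compare \cite{Liu}.

\begin{proof}
Assume $\|w\|_\infty=1$. Let $X\sim\pi_\eps$ and $Y=w(X)$. Put $m=\lceil L\rceil$. For $0\le i\le m$ let
\[
\eta_i=2^{-i},\qquad O_i=Y+\eta_iG_i ,
\]
where the $G_i$ are independent standard Gaussian vectors, independent of $X$. Using fresh randomness, draw $Y_i$ from the conditional law of $Y$ given $O_i$. Then $(Y,Y_i,O_i)$ and $(Y_i,Y,O_i)$ have the same law. In particular $G_i'=(O_i-Y_i)/\eta_i$ is a standard Gaussian vector, and
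\begin{equation}\label{eq:replica}
Y_i-Y=\eta_i(G_i-G_i').
\end{equation}

\emph{Step 1: the cost of an increment.} Put $\zeta_i=\frac{\sqrt\alpha}{16}(G_i-G_i')$. We claim that there is an event $\Omega_i$ with
\begin{equation}\label{eq:cost}
\PP(\Omega_i^c)\le\negl,\qquad \E[\Phi(\zeta_i)\,;\,\Omega_i]\le\eta_i^{-2}\|w\|^2+\negl .
\end{equation}
Let $S=(Y,Y_i)$, and write $I$ for mutual information. Since $G_i$ is independent of $Y$, and $Y,O_i,Y_i$ is a Markov chain,
\[
I(G_i;S)=I(O_i;Y_i\,|\,Y)\le I(O_i;Y_i)=I(O_i;Y)\le\frac{\|w\|^2}{2\eta_i^2}.
\]
By symmetry the same bound holds for $G_i'$.

Let $\Gamma$ be one of $\pm G_i,\pm G_i'$. Use the coupling of Lemma \ref{lem:loc}(b) to draw $X_\Gamma\sim\pi$, conditionally independent of $S$ given $\Gamma$. Then
\[
b_\Gamma:=\E[X_\Gamma|S]=\tfrac{\sqrt\alpha}4\,\E[\Gamma|S]+e_\Gamma,\qquad \E|e_\Gamma|^2\le8de^{-L}.
\]
The entropy bound on $\Lambda^*$ and the data processing inequality give
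\[
\E\Lambda^*(b_\Gamma)\le I(X_\Gamma;S)\le I(\Gamma;S)\le\frac{\|w\|^2}{2\eta_i^2}.
\]
By \eqref{eq:replica}, $G_i-G_i'$ is a function of $S$. Therefore
\[
\zeta_i=\tfrac14\big(b_{G_i}+b_{-G_i'}-e_{G_i}-e_{-G_i'}\big),
\]
and $-\zeta_i$ has the same expression in terms of $-G_i$ and $G_i'$. Let $\Omega_i$ be the event that all four vectors $e_\Gamma$ have length at most $c_1$. Markov's inequality, the convexity of $\Lambda^*$ and \eqref{eq:small} give \eqref{eq:cost}.

\emph{Step 2: the trace of an increment.} For $1\le i\le m$ put
\[
z_i=\frac{\sqrt\alpha}{48\eta_i}(Y_i-Y_{i-1})=\tfrac13\zeta_i-\tfrac23\zeta_{i-1}.
\]
As $\Phi$ is even and convex, $\Phi(z_i)\le\Phi(\zeta_i)+\Phi(\zeta_{i-1})$. Condition on $\mathcal F_i=\sigma(O_{i-1},O_i,Y_{i-1},Y_i)$. Then $z_i$ is fixed, and $X$ has law $u^2\pi_\eps$ with
\[
u(x)^2\propto\exp\Big(-\sum_{l\in\{i-1,i\}}\frac{|O_l-w(x)|^2}{2\eta_l^2}\Big).
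\]
This $u$ belongs to $H^1(\pi_\eps)$. At $x=X$, the gradient of $\log u^2$ is $\sum_l\nabla w(X)^{\mathsf T}G_l/\eta_l$. Hence
\[
4\,\E\|\nabla u\|^2=(\eta_{i-1}^{-2}+\eta_i^{-2})\|\nabla w\|^2 .
\]
Lemma \ref{lem:scalar} and the bound $|p|\le Cq$ together give
\[
\E\big[(z_i\cdot p(X))^2\,\big|\,\mathcal F_i\big]\le Cq\Big[|z_i|^2+\min\{\Phi(z_i),q|z_i|^2\}+L\|\nabla u\|^2\Big].
\]
Take expectations. On $\Omega_{i-1}\cap\Omega_i$ bound the minimum using \eqref{eq:cost}, and elsewhere use $|z_i|\le\eta_i^{-1}$. Also $\E|z_i|^2\le\eta_i^{-2}\|w\|^2$. Multiplying by $48^2\eta_i^2/\alpha$, we obtain
\begin{equation}\label{eq:level}
\E\big((Y_i-Y_{i-1})\cdot p(X)\big)^2\le CqL\big(\|w\|^2+L\|\nabla w\|^2\big)+\negl .
\end{equation}

\emph{Step 3: summation.} Condition on $(O_0,Y_0)$ and apply Lemma \ref{lem:scalar} to $z=c_1Y_0$. By \eqref{eq:small}, $\E(Y_0\cdot p(X))^2$ also satisfies the bound \eqref{eq:level}. By \eqref{eq:replica},
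\[
\E\big((Y-Y_m)\cdot p(X)\big)^2\le Cq^2d\,4^{-m}\le\negl .
\]
Now write $w(X)=Y_0+\sum_{i=1}^m(Y_i-Y_{i-1})+(Y-Y_m)$ and apply the triangle inequality to these $m+2$ terms.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sweep}}

Let $f_0,\dots,f_k$ be Borel functions on $\R^N$, bounded by $1$ in absolute value, such that $f_j$ does not depend on $x^j$ for $j\ge1$. For a measure $\lambda$ put $\cE(\lambda)=\sum_{j=1}^k\int(f_{j-1}-f_j)^2d\lambda$. We prove that
\begin{equation}\label{eq:chain}
\Var_\mu f_0\le CN\kappa\log^6(N\kappa/\delta)\,\cE(\mu)+\delta .
\end{equation}
This implies the theorem. Indeed the $P_j$ are orthogonal projections in $L^2(\mu)$. So $f_0=f$ and $f_j=P_jf_{j-1}$ give $\cE(\mu)=\|f\|_2^2-\|P^*f\|_2^2$. Reversing the order of the blocks gives the statement for $P$.

Put $d=N+1$ and $L=C_0\log(d\kappa/\delta)$. The absolute constant $C_0\ge1$ is chosen at the end.

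\emph{Step 1: reduction to {\rm(H)}.} We may take $V$ lower semicontinuous. It is then the increasing limit of coercive functions $V_l$, each a maximum of finitely many affine functions. Consider the density proportional to $e^{-s}$ on the polytope $\{(x,s):V_l(x)\le s\le l\}$. By dominated convergence, its $x$-marginal tends to $\mu$ in total variation and with second moments. Both sides of \eqref{eq:chain} pass to this limit. So we may assume that $\mu$ is such a marginal.

Let $\Sigma$ be the covariance of $\mu$. Replace $x$ by $\Sigma^{-1/2}(x-\E x)$, and replace $s$ by the normalized residual of its linear regression on $x$. We obtain an isotropic vector $\hat X$ in $\R^d$ with a log-affine density on a polytope. Regard the $f_j$ as functions on $\R^d$. They are all invariant along $e_d$, and $f_j$ is invariant along the subspace $E_j$ which is the image of the $j$th block under $\Sigma^{-1/2}$.

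We have $\R^d=E_1\oplus\dots\oplus E_k\oplus\R e_d$. Let $\Pi_j$ be the projection onto $E_j\oplus\dots\oplus E_k$ along the other summands. Then $\|\Pi_1\|=1$. The transpose of $\Pi_{j+1}$ extracts from a linear function of $X$ the part that depends on $X^{j+1},\dots,X^k$. Hence $\|\Pi_{j+1}\|^2=(1-\rho_j^2)^{-1}$, and
\begin{equation}\label{eq:Pi}
\sum_{j=1}^k\|\Pi_j\|^2\le2\kappa .
\end{equation}

Let $O=\hat X+\alpha^{-1/2}G$ with $G$ an independent standard Gaussian vector, and let $\pi^O$ be the conditional law of $\hat X$. By (F1), the Poincar\'e constant of $O$ is at most $C+1/\alpha$. By (F4),
\[
|\nabla_o\,\pi^o(f_0)|^2=\alpha^2|\Cov_{\pi^o}(f_0,x)|^2\le\alpha\Var_{\pi^o}f_0 .
\]
The law of total variance therefore gives $\Var_\mu f_0\le C\,\E\Var_{\pi^O}f_0$. Also $\E\,\cE(\pi^O)=\cE(\mu)$. By Lemma \ref{lem:loc}(a), a translate of $\pi^O$ satisfies (H) with probability at least $1-e^{-L}$. Translations preserve the invariances of the $f_j$. So it suffices to prove, under (H), that
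\begin{equation}\label{eq:goal}
\Var_\pi f_0\le Cd\kappa L^6\,\cE(\pi)+\negl .
\end{equation}
Indeed the total error is then at most $\delta$ once $C_0$ is large.

\emph{Step 2: summation by parts along a sweep.} Fix $0<\eps\le\frac1{4d}$ and work in $L^2(\pi_\eps)$. By \eqref{eq:comp},
\[
\cE(\pi_\eps)\le\bar\cE:=C\cE(\pi)+Cde^{-L}.
\]
For a smooth compactly supported field $w$, integration by parts gives
\[
\int w\cdot\nabla^2\varphi\,w\,d\pi_\eps=\int\Big((\partial^*w)(w\cdot p)-\big((w\cdot\nabla)w\big)\cdot p\Big)d\pi_\eps .
\]
Together with \eqref{eq:bochner}, this yields
\begin{equation}\label{eq:div}
\|\partial^*w\|^2\le C\big(\|w\cdot p\|^2+\|w\|^2+\|\nabla w\|^2+q\|w\|\,\|\nabla w\|\big).
\end{equation}
By density, \eqref{eq:div} holds for all $w\in H^1(\pi_\eps;\R^d)$. If $w$ takes values in a subspace along which a bounded function $f$ is invariant, then $\langle f,\partial^*w\rangle=0$. This follows from Fubini's theorem for compactly supported $w$, and from \eqref{eq:div} in general.

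For $t>0$ let $u=(1+t\cL)^{-1}f_0$ and $v=t\nabla u$. Then $\partial^*v=f_0-u$. Put
\[
S=\langle f_0,\partial^*v\rangle=\|f_0-u\|^2+t\|\nabla u\|^2 .
\]
By (F4) and the formula $u=\int_0^\infty e^{-s}e^{-st\cL}f_0\,ds$,
\begin{equation}\label{eq:v}
\|v\|^2\le tS,\qquad\|\nabla v\|^2\le S,\qquad\|v\|_\infty\le2\sqrt t .
\end{equation}
Let $v_j$ be the component of $v$ in $E_j$. The component along $e_d$ contributes nothing to $S$, and $\langle f_j,\partial^*v_j\rangle=0$. Hence
\[
S=\sum_{j=1}^k\langle f_0-f_j,\partial^*v_j\rangle=\sum_{j=1}^k\langle f_{j-1}-f_j,\partial^*(\Pi_jv)\rangle ,
\]
and so
\begin{equation}\label{eq:S}
S^2\le\bar\cE\sum_{j=1}^k\|\partial^*(\Pi_jv)\|^2 .
\end{equation}

\emph{Step 3: the interior.} Take $\eps=\eps_0:=\frac1{4d}$ and $t=1/\alpha$. Proposition \ref{prop:trace}, \eqref{eq:div} and \eqref{eq:v} give
\[
\|\partial^*(\Pi_jv)\|^2\le\|\Pi_j\|^2(CdL^5S+\negl).
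\]
By \eqref{eq:Pi} and \eqref{eq:S}, $S\le Cd\kappa L^5\bar\cE+\negl$. The spectral gap of $\cL$ is at least $\alpha$, so $\Var_{\pi_{\eps_0}}f_0\le2S$. With $r_0=1-\eps_0$, \eqref{eq:dil} and \eqref{eq:comp} now give
\begin{equation}\label{eq:bulk}
\int\big(f_0(r_0x)-\pi_{\eps_0}(f_0)\big)^2d\pi(x)\le Cd\kappa L^5\bar\cE+\negl .
\end{equation}

\emph{Step 4: the boundary layer.} It remains to compare $f_0(r_0x)$ with $f_0(x)$. We use dyadic dilations, in the spirit of \cite{Fer}. Let $m=\lceil L\rceil$ and $\eps_i=2^{-i}\eps_0$. Put $r_i=1-\eps_i$ for $i\le m$, and $r_{m+1}=1$. Let
\[
K^\circ=r_mK\cap\{|x|\le R\},\qquad R=\sqrt{2d}+\sqrt{2L/\alpha}.
\]
By \eqref{eq:dil} and (F4), $\pi(K\setminus K^\circ)\le\negl$. Also $R^2\le CdL^2$.

Fix $0\le i\le m$, and apply Step 2 with $\eps=\eps_{i+1}$, $q=L/\eps$ and $t=q^{-2}$. The trivial bound $|p|\le Cq$, \eqref{eq:div} and \eqref{eq:v} give $\|\partial^*(\Pi_jv)\|^2\le C\|\Pi_j\|^2S$. Thus $S\le C\kappa\bar\cE$.

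For $r\in[r_i,r_{i+1}]$ we have $rK^\circ\subset(1-\eps)K$. So \eqref{eq:dil} and \eqref{eq:comp} give $\int_{K^\circ}h(rx)\,d\pi(x)\le C\int h\,d\pi_\eps$ for $h\ge0$. Moreover $r_{i+1}-r_i\le2\eps$. Write $f_0=(f_0-u)+u$ and integrate $\nabla u$ along rays:
\[
\int_{K^\circ}\big(f_0(r_{i+1}x)-f_0(r_ix)\big)^2d\pi\le C\big(\|f_0-u\|^2+\eps^2R^2\|\nabla u\|^2\big)\le CR^2L^2S\le Cd\kappa L^4\bar\cE .
\]
The triangle inequality over $0\le i\le m$ gives
\[
\int\big(f_0(x)-f_0(r_0x)\big)^2d\pi\le Cd\kappa L^6\bar\cE+\negl .
\]
Together with \eqref{eq:bulk}, this proves \eqref{eq:goal}. \qed

\subsection{Proof of Theorem \ref{thm:rate}}

(a) Let $|f|\le1$, $a_n=\Var_\mu(P^nf)$ and $T=CN\kappa\log^6(N\kappa/\delta)\ge1$. Theorem \ref{thm:sweep} applied to $P^nf$ reads $a_n\le T(a_n-a_{n+1})+\delta$. Hence $a_{n+1}-\delta\le(1-1/T)(a_n-\delta)$, and $a_n\le e^{-n/T}+\delta$. Taking $\delta=\gamma^2/2$ with $\gamma\in(0,\frac12]$, we get
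\begin{equation}\label{eq:decay}
\|P^nf-\mu(f)\|_{L^2(\mu)}\le\gamma\qquad\text{for }n\ge CN\kappa\log^7(N\kappa/\gamma).
\end{equation}
The same holds for $P^*$. Apply it to $f=M^{-1}d\nu/d\mu$ with $\gamma=\eps/M$.

(b) The slow mode is a wave of mass that travels around the cycle of blocks. Related examples appear in \cite{RR}. Let $b=N/k$, $y_j=\|x^j\|_1/b$ and $s=1-\|x\|_1$. Under $\mu$, the vector $(by_1,\dots,by_k,s)$ has the Dirichlet law with parameters $(b,\dots,b,1)$, which is log-concave.

After an update of block $j$, both $y_j$ and $s$ have conditional mean $(by_j+s)/(b+1)$. So the mean of $(y_1,\dots,y_k,s)$ evolves linearly. Suppose that
\begin{equation}\label{eq:root}
(b+1)\zeta^k=\zeta^{k-1}+b .
\end{equation}
Then one sweep multiplies the vector $(\zeta,\dots,\zeta^k,\zeta^k)$ by $\lambda=\zeta^k$. If $\zeta\ne1$, then $\lambda\neq1$ by \eqref{eq:root}. We claim that some root $\zeta\ne1$ satisfies $|\lambda|\ge e^{-C/(Nk)}$.

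All roots lie in the closed unit disc, the root $1$ is simple, and the product of the moduli is $b/(b+1)$. So every root has $|\lambda|\ge e^{-k/b}$. This proves the claim when $k$ is bounded by an absolute constant. For larger $k$, the map
\[
z\mapsto\frac1k\Big(2\pi i+\log\Big(1+\frac{1-e^z}b\Big)\Big)
\]
sends the disc $|z|\le7/k$ into itself. It has a fixed point $z\ne0$, and $\zeta=e^{-z}\neq1$ solves \eqref{eq:root}. Since $\operatorname{Re}z\ge0$,
\[
-\log|\lambda|=\log\Big|1+\frac{1-e^z}b\Big|\le\frac{\operatorname{Re}(1-e^z)}b+\frac{|1-e^z|^2}{2b^2}\le\frac{C|z|^2}b\le\frac C{Nk}.
\]
The claim follows.

A left eigenvector gives a nonzero complex linear function $F$ of $(y,s)$ with $PF=\lambda F$. It has mean zero because $\lambda\ne1$. Normalize it so that $\|F\|_2=1$ and $\|\operatorname{Re}F\|_2^2\ge\frac12$. Let $\sigma$ be the sign of $\operatorname{Re}F$, and let $\nu$ have density $1+\frac12(\sigma-\mu(\sigma))$ with respect to $\mu$. Then $\nu$ is $2$-warm, and $|\nu(F)|\ge\frac12\|\operatorname{Re}F\|_1\ge c$ by (F3). The density $h_n$ of $\nu P^n$ satisfies $|h_n-1|\le1$. Therefore
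\[
c^2|\lambda|^{2n}\le|\nu P^n(F)|^2\le\|h_n-1\|_2^2\le\|\nu P^n-\mu\|_{\rm TV}.
\]
This proves (b). \qed

\subsection{Proof of Theorem \ref{thm:conc}}

Since $\PP_\nu\le M\PP_\mu$, it suffices to bound the probability by $\eta/M$ for the stationary chain. Let $r$ be the smallest even integer with $r\ge\log(M/\eta)$. Put $g=(f-\mu(f))/2$ and $\gamma=(t/12)^r/r$. By \eqref{eq:decay}, there is an integer $T\le CN\kappa r^7\log^7(N\kappa/t)$ such that $\|P^lh-\mu(h)\|_2\le\gamma$ for all $|h|\le1$ and $l\ge T$.

Suppose that the times $i_1<\dots<i_l$ are at least $T$ apart and that $|h_j|\le1$. Removing the last factor repeatedly by the Markov property gives
\[
\Big|\E_\mu\prod_{j=1}^lh_j(Z_{i_j})-\prod_{j=1}^l\mu(h_j)\Big|\le l\gamma .
\]
Split $\{1,\dots,n\}$ into residue classes modulo $T$. Let $\bar g$ be the average of $g(Z_i)$ over one class, which has $m\ge\lfloor n/T\rfloor$ elements. Expand $\bar g^r$ and compare each monomial with the independent case. Hoeffding's moment bound for independent variables gives
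\[
\E_\mu\bar g^r\le(Cr/m)^{r/2}+r\gamma\le2(t/12)^r ,
\]
because the assumption on $n$ makes $m$ at least a large constant times $r/t^2$. By Minkowski's inequality, $\frac1n\sum_{i=1}^nf(Z_i)-\mu(f)$ has $L^r$ norm at most $t/3$. Markov's inequality bounds the probability by $3^{-r}\le\eta/M$. \qed

\begin{thebibliography}{99}\small
\bibitem{ALZ} F. Ascolani, H. Lavenant and G. Zanella. Entropy contraction of the Gibbs sampler under log-concavity. Preprint, 2024.
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem{BaKa} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.
\bibitem{BK} P. Bizeul and B. Klartag. Distances between non-symmetric convex bodies: optimal bounds up to polylog factors. Preprint, 2025.
\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.
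\bibitem{BR} A. Blanca and M. T. Rafid. Optimal mixing of the systematic scan dynamics via approximate tensorization of entropy. arXiv:2609.05750.
\bibitem{Caf} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214 (2000).
\bibitem{Ch} P. Chernoff. Essential self-adjointness of powers of generators of hyperbolic equations. \emph{J. Funct. Anal.} 12 (1973).
\bibitem{CE} D. Cordero-Erausquin. Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.} 161 (2002).
\bibitem{CK} D. Cordero-Erausquin and B. Klartag. Moment measures. \emph{J. Funct. Anal.} 268 (2015).
\bibitem{El} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{EL} R. Eldan and J. Lehec. Bounding the norm of a log-concave vector via thin-shell estimates. \emph{Lecture Notes in Math.} 2116 (2014).
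\bibitem{Fer} M. Fernandez V. Improved $\ell_0$-isoperimetry for convex bodies via mass transport. arXiv:2608.27854.
\bibitem{Fra} M. Fradelizi. Sections of convex bodies through their centroid. \emph{Arch. Math.} 69 (1997).
\bibitem{GM} J. Gaitonde and E. Mossel. Comparison theorems for the mixing times of systematic and random scan dynamics. arXiv:2410.11136.
\bibitem{GDK} A. Goyal, G. Deligiannidis and N. Kantas. Mixing time bounds for the Gibbs sampler under isoperimetry. Preprint, 2025.
\bibitem{Kl14} B. Klartag. Logarithmically-concave moment measures I. \emph{Lecture Notes in Math.} 2116 (2014).
\bibitem{Kl23} B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inven. Anal.} (2023).
\bibitem{KL} B. Klartag and J. Lehec. Bourgain's slicing problem and KLS isoperimetry up to polylog. \emph{Geom. Funct. Anal.} 32 (2022).
\bibitem{KM} A. Kolesnikov and E. Milman. Local $L^p$-Brunn--Minkowski inequalities for $p<1$. \emph{Mem. Amer. Math. Soc.} 277 (2022).
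\bibitem{KV} Y. Kook and S. Vempala. Spectral gaps of Hit-and-Run and Coordinate Hit-and-Run. arXiv:2608.16878.
\bibitem{LV} A. Laddha and S. Vempala. Convergence of Gibbs sampling: Coordinate Hit-and-Run mixes fast. \emph{Discrete Comput. Geom.} 70 (2023).
\bibitem{Let} B. Letwin. The KLS constant is $O(\log^{1/4}n)$. arXiv:2607.24164.
\bibitem{Liu} J. Liu. Minoration via mixed volumes and Cover's problem for general channels. \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem{LWK} J. S. Liu, W. H. Wong and A. Kong. Covariance structure of the Gibbs sampler with applications to the comparisons of estimators and augmentation schemes. \emph{Biometrika} 81 (1994).
\bibitem{LSX} Y. Liu, Q. Sun and G. Xiong. The centered logarithmic Brunn--Minkowski inequality. arXiv:2610.10152.
\bibitem{NS} H. Narayanan and P. Srivastava. On the mixing time of coordinate Hit-and-Run. \emph{Combin. Probab. Comput.} 31 (2022).
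\bibitem{OAI} OpenAI. The logarithmic Brunn--Minkowski conjecture. Preprint, September 2026, github.com/openai/math.
\bibitem{RR} G. Roberts and J. Rosenthal. Surprising convergence properties of some simple Gibbs samplers under various scans. \emph{Int. J. Stat. Probab.} (2015).
\bibitem{RS} G. Roberts and S. Sahu. Updating schemes, correlation structure, blocking and parameterization for the Gibbs sampler. \emph{J. Roy. Statist. Soc. B} 59 (1997).
\bibitem{RV} M. Rudelson and R. Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. \emph{Comm. Pure Appl. Math.} 61 (2008).
\bibitem{WW} N.-Y. Wang and L. Wu. Convergence rate and concentration inequalities for Gibbs sampling in high dimension. \emph{Bernoulli} 20 (2014), 1698--1716.
\end{thebibliography}

\end{document}
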